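# Formal–analytic rigidity of codimension one foliations: formal integrability by quadratures is the only obstruction

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\omega$ define a germ of singular holomorphic foliation of codimension one in $(\mathbb C^n,0)$. We prove that every formal conjugacy to another holomorphic foliation can be approximated to any order by analytic conjugacies, unless $\omega/\sqrt g$ is closed for some formal series $g$. No assumption is made on the singularity. In dimension two, the conclusion also holds for every dicritical germ and every germ that is not of second type. For planar vector fields under the same hypotheses, every formal conjugacy converges.

## 1. Introduction

A *foliation* will mean a germ at $0\in\mathbb C^n$, $n\ge2$, defined by a holomorphic 1-form $\omega$ with $\omega\wedge d\omega=0$, $\omega(0)=0$, and zero set of codimension at least two. A *formal conjugacy* from $\mathcal F$ to $\mathcal F'$ is a formal diffeomorphism $\Phi$ such that $\Phi^*\omega'$ is a formal unit times $\omega$. We call $\mathcal F$ *rigid* if every foliation formally conjugate to it is analytically conjugate to it. A basic problem of the local theory is to decide which foliations are rigid.

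### Previous results

Saddle-nodes and non-linearizable resonant saddles are not rigid [MR1, MR2], nor are saddles with an irrational non-Brjuno eigenvalue ratio [PY]. For degenerate singularities in the plane, the following is known.

* Cerveau and Moussu [CM] deduced the rigidity of generic cusps from a rigidity theorem for groups of germs in one variable; see also [EISV]. The other nilpotent singularities were studied family by family [Me, BMS, MeS], most recently the generalized Poincaré–Dulac family of Fernández-Sánchez and Mozo-Fernández [FM].
* Voronin [Vo] and Le Floch [LF] proved rigidity of generic non-dicritical germs, using non-solvable projective holonomy.
* Ortiz-Bobadilla, Rosales-González and Voronin [ORV] treated generic dicritical foliations and vector fields. Calsamiglia [Ca] treated all foliations that become regular after one blow-up.

In higher dimension there are classification results for special families, such as [FMN]. All these theorems require a genericity assumption or a prescribed reduction of singularities. We remove both restrictions.

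### New results

Consider the linear equation
$$dg\wedge\omega=2g\,d\omega. \tag{1}$$
For $g\neq0$ it says that $\omega/\sqrt g$ is closed, so that the foliation is integrated by one quadrature.

For $n=2$, fix a reduction of singularities with at least one blow-up. A saddle-node of the reduction is *tangent* if its weak separatrix lies in the exceptional divisor. A foliation with no tangent saddle-node is said to be of *second type*.

**Definition.** A foliation of $(\mathbb C^2,0)$ is *exceptional* if all of the following hold.

* **(E1)** Equation (1) has a nonzero solution $g\in\mathbb C[[x,y]]$.
* **(E2)** The foliation is non-dicritical and has no tangent saddle-node.
* **(E3)** At each non-degenerate singular point of the reduction, the eigenvalue ratio is a negative real number that is rational or non-Brjuno.
* **(E4)** In each projective holonomy group, the elements tangent to the identity form a cyclic, possibly trivial, group.

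Write $\varphi_V^s$ for the flow of a vector field $V$.

**Theorem A.** *Let $\mathcal F$ be a non-exceptional foliation of $(\mathbb C^2,0)$. Every formal conjugacy $\Phi$ from $\mathcal F$ to a foliation $\mathcal F'$ has the form*
$$\Phi(z)=\varphi_{X'}^{s(z)}(\Phi_0(z)),$$
*where $\Phi_0$ is an analytic conjugacy, $X'$ is a holomorphic vector field generating $\mathcal F'$, and $s$ is a formal series with $s(0)=0$. In particular $\mathcal F$ is rigid.*

**Theorem B.** *Let $X$ generate a non-exceptional foliation of $(\mathbb C^2,0)$, and let $Y=fX$ with $0\ne f\in\mathbb C\{x,y\}$. Every formal diffeomorphism that transforms $Y$ into a holomorphic vector field converges.*

A *transverse section* of a foliation is its pull-back by an embedding $\iota:(\mathbb C^2,0)\to(\mathbb C^n,0)$ for which $\iota^*\omega$ has an isolated zero. Transverse sections exist [MM].

**Theorem C.** *Let $\mathcal F$ be a foliation of $(\mathbb C^n,0)$. Suppose that (1) has no nonzero formal solution, or that some transverse section of $\mathcal F$ is non-exceptional. Then every formal conjugacy from $\mathcal F$ to another foliation agrees to any prescribed order with an analytic conjugacy. In particular $\mathcal F$ is rigid.*

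Three consequences follow at once.

1. Every dicritical planar foliation is rigid. So is every foliation with a dicritical transverse section.
2. Every planar foliation that is not of second type is rigid. This includes the germs of [FM], whose reduction has a saddle-node at a corner.
3. Two real analytic planar vector field germs that are $C^\infty$ conjugate are analytically conjugate, provided their complexified foliations are singular and non-exceptional. Indeed, the Taylor series of the conjugacy converges by Theorem B.

Section 8 shows that the square root in (1) cannot be removed. We do not claim that every exceptional germ fails to be rigid: the foliation $d(xy)=0$ is exceptional and rigid.

### Method and credits

Proving convergence on one transversal and then extending it along the divisor is the strategy of [CM, LF]. The main new step in the plane is that *divergence* on a transversal produces a global formal solution of (1), whatever the reduction. We use transversely formal functions as in [MS]. We compare holonomy groups across corners in the spirit of work on Liouvillian integrability, such as [Pa]. Theorem C rests on an Artin approximation theorem for unfoldings (Proposition 6).

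## 2. Preliminaries

We write $\mathfrak m$ for the maximal ideal of a ring of formal series.

### 2.1. Slides

Let $V$ be a holomorphic vector field with $\omega'(V)=0$. By integrability, $L_V\omega'$ is a holomorphic multiple of $\omega'$. Hence the map $(s,w)\mapsto\varphi_V^s(w)$ pulls $\omega'$ back to a unit times $\omega'(w)$.

Given a map $\Psi$ and a function $s$ on its source, the *slide* $\varphi^s_V(\Psi)$ is the map $z\mapsto\varphi_V^{s(z)}(\Psi(z))$. We have
$$\varphi_V^s(\Psi)^*\omega'=\text{unit}\cdot\Psi^*\omega',\qquad \varphi_V^{s'}\big(\varphi_V^s(\Psi)\big)=\varphi_V^{s+s'}(\Psi). \tag{2}$$
These identities also hold formally. If $V(0)=0$ and $s(0)=0$, a slide of a formal conjugacy is a formal conjugacy.

Call a formal conjugacy *approximable* if it is an $\mathfrak m$-adic limit of analytic conjugacies.

**(S)** *If a sequence of successive slides of $\Phi$ converges to an approximable conjugacy, then $\Phi$ is approximable.*

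Indeed, some finite number of these slides makes $\Phi$ congruent modulo $\mathfrak m^N$ to an analytic conjugacy. Apply to that conjugacy the inverse slides, with truncated times.

Pulling $\omega'$ back by a truncation of $\Phi$ and multiplying it by a unit, we can always arrange, for any given $N$, that
$$\Phi\equiv\mathrm{id},\qquad\omega'\equiv\omega\pmod{\mathfrak m^N}. \tag{3}$$

### 2.2. Artin's theorem

A formal solution $w(z)$, with $w(0)=0$, of a holomorphic system $H(z,w)=0$ is an $\mathfrak m$-adic limit of convergent solutions [Ar]. We also use the following consequence.

**(A)** *If the system is square and $\det\partial_wH(z,w(z))\neq0$ as a series, then $w(z)$ converges.*

For a solution $w'$ close to $w$, we have $0=H(z,w')-H(z,w)=Q\cdot(w'-w)$ with $\det Q\ne0$, so $w'=w$.

### 2.3. Transversely formal functions

Let $\pi:(M,E)\to(\mathbb C^2,0)$ be a composition of point blow-ups, and let $I$ be the ideal sheaf of $E$. The dual graph of $E$ is a tree. A *transversely formal* (t.f.) function is a section of $\varprojlim\mathcal O_M/I^k$ over an open subset of $E$.

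Near a point where $E=\{v=0\}$, a t.f. function is a series $\sum c_m(u)v^m$ whose coefficients are holomorphic on a common disc. At a corner $E=\{uv=0\}$, it is a formal series that has this form with respect to each of the two variables. A t.f. germ is determined by its Taylor series. We say it *converges at $p$* if its Taylor series at $p$ converges.

**(T1)** The global t.f. functions are the pull-backs of $\mathbb C[[x,y]]$. Those that converge everywhere are the pull-backs of $\mathbb C\{x,y\}$. Moreover $H^1(E,\mathcal O_M|_E)=0$.

This follows from $\pi_*\mathcal O_M=\mathcal O$, $R^1\pi_*\mathcal O_M=0$, and Grauert's theorem on formal functions.

**(T2)** Convergence is an open condition on $E$. A t.f. germ at $p$ that converges on a punctured neighbourhood of $p$ in one branch of $E$ converges at $p$.

Indeed, a bound $|c_m|\le CR^m$ on a small circle extends inside it by the maximum principle.

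**(T3)** Let $H(w)$ be a square system of power series in $w$ with t.f. coefficients, and let $\delta=\det DH(0)\neq0$. If $H(0)\in\delta^2I^k$ with $k\ge1$, then $H(w)=0$ has a unique solution in $\delta I^k$.

To see this, put $w=\delta r$, multiply by the adjugate of $DH(0)$, divide by $\delta^2$, and solve by $I$-adic iteration.

The Jacobian of $\pi$ vanishes only on $E$. So (T3) gives a constant $c$ with the following property. Every t.f. map $\Psi\equiv\pi\bmod I^N$, with $N>c$, has a lift $\tilde\Psi\equiv\mathrm{id}\bmod I^{N-c}$ satisfying $\pi\circ\tilde\Psi=\Psi$. The lift is unique because $\pi$ is birational.

### 2.4. Reduced singular points

Let $\pi$ reduce $\mathcal F$, and write $\tilde{\mathcal F}=\pi^*\mathcal F$. We refer to [IY] for the classical normal forms and linearization theorems.

A singular point of $\tilde{\mathcal F}$ is *integrable* if it has a nonconstant holomorphic first integral. In suitable coordinates it then has the first integral $F=u^\alpha v^\beta$, with $\alpha,\beta$ coprime and positive, and all its formal first integrals are series in $F$. By [MM], a point with a nonconstant formal first integral is integrable. At a non-integrable point, the holonomy of a separatrix with nonzero eigenvalue has infinite order [MM, MR1].

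A *node* is a reduced singular point with positive eigenvalue ratio. Finitely many blow-ups move a node or a tangent saddle-node to a corner. Call $\pi$ *adapted* to a curve if:

* it dominates the fixed reduction;
* the total transform of the curve has normal crossings;
* if there are nodes or tangent saddle-nodes, at least one of them is at a corner.

Adapted reductions exist. Failure of (E2), (E3) or (E4) persists under blow-ups, so it suffices to verify exceptionality on an adapted reduction.

Suppose $\mathcal F$ is non-dicritical. We call a node or saddle-node at a corner an *attracting corner*. At such a point there are coordinates with $E=\{uv=0\}$ and a generator
$$\tilde X=u^{k+1}\partial_u+vA(u,v)\partial_v,\qquad k\ge0,\quad A(0,0)>0. \tag{4}$$
For a saddle-node, this is Dulac's form with the weak separatrix straightened.

Near the corner, $\operatorname{Re}A\ge\lambda>0$. Fix a small $u_0>0$. For $0<u\le u_0$, let $T_u$ be the holonomy transport along the real segment from the vertical transversal at $u_0$ to the one at $u$. All the $T_u$ are defined and injective on one disc, and
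$$|T_u(v)|\le|v|\exp\Big(-\lambda\int_u^{u_0}r^{-k-1}dr\Big). \tag{5}$$
The right side tends to $0$ as $u\to0$.

## 3. Symmetries of a divergent series

Let $\mathrm{Diff}$ be the group of holomorphic diffeomorphisms of $(\mathbb C,0)$. On a germ $\Sigma$ of smooth curve we use two kinds of *classes*:

* a *multiplicative class* is a set $\mathrm{Diff}\circ\phi$, where $\phi$ is a formal coordinate;
* an *additive class* is a set $\phi+\mathcal O_\Sigma$, where $\phi$ is a formal function.

A class is *divergent* if its representatives diverge. Classes pull back under a finite holomorphic map $\rho$ of degree $d$: take $(\phi\circ\rho)^{1/d}$ in the first case and $\phi\circ\rho$ in the second. This operation is well defined, is compatible with composition, and preserves divergence.

The multiplicative case of the next lemma is the rigidity theorem for groups of germs [CM, EISV]. We prove both cases together.

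**Lemma 1.** *The group $G_1$ of elements of $\mathrm{Diff}$ that are tangent to the identity and preserve a given divergent class is cyclic.*

*Proof.* Choose a representative $\phi(\zeta)$ with $\phi(0)=0$, and with $\phi'(0)=1$ in the multiplicative case. Each $\gamma\in G_1$ satisfies
$$\phi\circ\gamma=H_\gamma(\zeta,\phi),$$
where $H_\gamma$ is holomorphic and $\partial_2H_\gamma(0,0)=1$. Explicitly, $H_\gamma(\zeta,\phi)$ is $\gamma^\sharp(\phi)$ with $\gamma^\sharp=\phi\gamma\phi^{-1}$, or $\phi+b_\gamma(\zeta)$.

*Sectorial solutions.* Fix $h=\zeta+c\zeta^{k+1}+\cdots\in G_1$ with $c\neq0$. Let $S_j$, $j\in\mathbb Z/2k$, be small sectors of opening $3\pi/2k$ bisected by the successive attracting and repelling directions of $h$. On $S_j$ there is a Fatou coordinate $w_j$, asymptotic to a formal one, with
$$w_j\circ h=w_j+1,\qquad w_j'\sim1/(c\zeta^{k+1}).$$

On $S_j$ there is also a holomorphic solution $\phi_j$ of $\phi_j\circ h=H_h(\zeta,\phi_j)$ that is asymptotic to $\phi$. In the multiplicative case, take $\phi_j=(w_j^\sharp)^{-1}\circ w_j$, where $w_j^\sharp$ is the suitably normalized Fatou coordinate of $h^\sharp$. In the additive case, take $-\sum_{m\ge0}b_h\circ h^m$ on attracting sectors and $\sum_{m\ge1}b_h\circ h^{-m}$ on repelling ones. These sums converge because $b_h=O(\zeta^{k+1})$ and $|h^{\pm m}(\zeta)|\le C(m+|\zeta|^{-k})^{-1/k}$. The same estimate, applied after subtracting a Taylor polynomial from $\phi$, gives the asymptotic expansion.

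*Their differences.* Put $\delta_j=\phi_{j+1}-\phi_j$ on $S_j\cap S_{j+1}$. In the additive case $\delta_j$ is $h$-invariant. In the multiplicative case the function
$$w_j^\sharp\circ\phi_{j+1}-w_j^\sharp\circ\phi_j=(1+o(1))\,\delta_j/(c\zeta^{k+1})$$
is $h$-invariant. In both cases the invariant function is 1-periodic in $w_j$ and tends to zero. Its Fourier expansion shows that either $\delta_j=0$ or
$$\delta_j=C\zeta^\ell e^{2\pi imw_j}(1+o(1)), \tag{6}$$
with $C\ne0$, $\ell\in\{0,k+1\}$ and $m\in\mathbb Z\setminus\{0\}$. In particular $\delta_j=O(e^{-\varepsilon/|\zeta|^k})$. Since $\phi$ diverges, some $\delta_j$ is nonzero.

*Other elements of $G_1$.* Let $\gamma\in G_1$. On slightly smaller sectors, the functions $e_j=\phi_j\circ\gamma-H_\gamma(\zeta,\phi_j)$ are asymptotic to zero. Their successive differences are exponentially small of order $k$. By the Ramis–Sibuya theorem [LR], their asymptotic expansion is therefore of Gevrey order $1/k$. The sectors have opening greater than $\pi/k$, so Watson's lemma gives $e_j=0$.

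It follows that $\delta_j\circ\gamma=(1+o(1))\delta_j$. Choose $j$ with $\delta_j\ne0$. By (6), $w_j\circ\gamma-w_j$ tends to an element of $\frac1m\mathbb Z$. If $\gamma=\zeta+c'\zeta^{k'+1}+\cdots$ with $c'\neq0$, this difference is equivalent to $(c'/c)\zeta^{k'-k}$. Thus $k'\ge k$, and exchanging $h$ and $\gamma$ gives $k'=k$. Hence $\gamma\mapsto c'/c$ embeds $G_1$ in $\frac1m\mathbb Z$. ∎

**Corollary 2.** *If a finitely generated group $\Gamma\subset\mathrm{Diff}$ preserves a divergent class, there is a formal vector field $\nu\neq0$ with $\nu(0)=0$ and $\gamma_*\nu=\pm\nu$ for all $\gamma\in\Gamma$.*

*Proof.* If $\Gamma\cap G_1$ is generated by $h\ne\mathrm{id}$, then $\gamma h\gamma^{-1}=h^{\pm1}$ for all $\gamma\in\Gamma$. Take $\nu=\log h$.

Otherwise the multiplier embeds $\Gamma$ in $\mathbb C^*$. Then $\Gamma$ is finite, or it centralizes an element whose multiplier is not a root of unity. In either case $\Gamma$ is linear in some formal coordinate $\zeta$. Take $\nu=\zeta\partial_\zeta$. ∎

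## 4. Divergence produces an integrating factor

Assume $\mathcal F$ is non-dicritical. Let $E^\circ\subset E$ be the complement of a finite set containing the singular points. For $p\in E^\circ$, let $\Sigma_p$ be the local leaf space at $p$.

A *transverse class* is a family of classes $\kappa_p$ on $\Sigma_p$, for $p\in E^\circ$, all of the same kind, such that:

* the family is invariant under holonomy transport along paths in $E^\circ$;
* near each integrable corner, with first integral $F=u^\alpha v^\beta$, the $\kappa_p$ on both branches are the pull-backs by $F$ of a single class on $(\mathbb C,0)$.

**Proposition 3.** *Suppose $\tilde{\mathcal F}$ has no node and no tangent saddle-node, and carries a transverse class with every $\kappa_p$ divergent. Then $\mathcal F$ is exceptional.*

*Proof.* Condition (E2) is assumed, and (E4) follows from Lemma 1.

If (E3) fails, some local holonomy $h$ has a multiplier $\mu$ that is off the unit circle or of Brjuno type. Every holomorphic germ with this multiplier is linearizable, so we may take $h=\mu\zeta$. In the multiplicative case, linearizing $h^\sharp$ gives a representative that commutes with $h$ and is therefore linear. In the additive case, $\phi(\mu\zeta)-\phi(\zeta)$ converges and $|\mu^m-1|\ge C^{-m}$, so $\phi$ converges. Both conclusions contradict divergence.

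It remains to prove (E1). By (T1), it suffices to construct a nonzero global t.f. solution of (1) for $\pi^*\omega$.

At a regular point write $\pi^*\omega=P\,d\zeta$, where $\zeta$ is a submersive first integral. A formal tensor $\vartheta=B(\zeta)\partial_\zeta^{\otimes2}$ on the leaf space gives the t.f. solution
$$g=P^2B(\zeta), \tag{7}$$
which does not depend on the choice of $\zeta$.

*Step 1: clusters.* Cut the dual tree at the non-integrable corners, and call the resulting subtrees *clusters*. Fix a cluster. For each component $D$ in it, choose a base point, with leaf space $\Sigma_D$ and holonomy group $H_D$.

For each corner $e=D\cap D'$ inside the cluster, choose paths from the two base points to points near $e$. The first integral at $e$ then gives finite maps $F_{e,D}:\Sigma_D\to(\mathbb C,0)$ and $F_{e,D'}:\Sigma_{D'}\to(\mathbb C,0)$. There are a germ of disc $T$ and finite maps $\rho_D:T\to\Sigma_D$ such that, for every such corner,
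$$F_{e,D}\circ\rho_D=F_{e,D'}\circ\rho_{D'}. \tag{8}$$
To construct them, add the vertices of the tree one at a time. At each step, replace $T$ by a ramified cover on which the required root exists.

By (8), the classes on the $\Sigma_D$ all pull back to the same divergent class on $T$. Every $h\in H_D$ has finitely many lifts through $\rho_D$, given in suitable coordinates by $h(\zeta^d)^{1/d}$. All these lifts, for all $D$ in the cluster, generate a finitely generated group that preserves this class. Let $\nu$ be given by Corollary 2.

The tensor $\nu^{\otimes2}$ is invariant under the deck group of $\rho_D$, which consists of the lifts of the identity. It therefore descends to a nonzero tensor
$$\vartheta_D=B_D(\zeta)(\zeta\partial_\zeta)^{\otimes2},\qquad B_D\in\mathbb C[[\zeta]],$$
on $\Sigma_D$, and $\vartheta_D$ is $H_D$-invariant. Holonomy transport and (7) give a nonzero t.f. solution $g_D$ along $D$ minus the singular points.

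*Step 2: integrable points.* Let $p\in D$ be integrable, with $F=u^\alpha v^\beta$ and $D=\{u=0\}$. The local holonomy acts on $\zeta=F^{1/\alpha}$ as a rotation of order $\alpha$. Hence
$$\vartheta_D=B(F)(F\partial_F)^{\otimes2}$$
for a formal series $B$. Write $\pi^*\omega=P\,dF/F$, with $P$ holomorphic. Then $g_D=P^2B(F)$, which is t.f. at $p$.

If $p=D\cap D'$, the series $B$ is the same on both sides. This follows from (8), since both tensors pull back to $\nu^{\otimes2}$. So $g_D$ and $g_{D'}$ glue at $p$.

*Step 3: non-integrable points.* Let $p\in D$ be non-integrable. Write $\pi^*\omega=P\tilde\omega$, where $\tilde\omega$ has an isolated zero, and let $\tilde X$ be the dual vector field of $\tilde\omega$. The formal normal form of a reduced singularity has a monomial integrating factor. So there is a nonzero formal series $f$ at $p$ with
$$\tilde Xf=(\operatorname{div}\tilde X)f.$$

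We claim that $f$ is t.f. Let $\{v=0\}$ be a branch of $E$ at $p$. Since there is no tangent saddle-node, $r(u)=(\tilde Xu)(u,0)$ has a simple zero. Write $f=\sum f_m(u)v^m$. Each $f_m$ satisfies an equation
$$r f_m'+a_mf_m=d_m.$$
Here $a_m$ is holomorphic on a fixed disc, and $d_m$ is a combination of the $f_j$ and $f'_j$, $j<m$, with coefficients holomorphic on that disc. The only singularity of this equation in the disc is a regular one at $0$. By induction, the formal solution $f_m$ converges and extends to the whole disc. This proves the claim.

Thus $g_p=(Pf)^2$ is a nonzero t.f. solution at $p$. At nearby regular points of $D$, the quotient $g_D/g_p$ is an element of $\mathbb C((\zeta))$ that is invariant under the local holonomy. This holonomy has infinite order, whereas a nonconstant formal Laurent series has finite stabilizer. So $g_D$ is a nonzero constant multiple of $g_p$, and it extends through $p$.

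*Step 4: gluing.* We now have a solution along each cluster. At a corner joining two clusters, the two solutions differ by a nonzero constant factor, by Step 3. The clusters form a tree, so we can rescale the solutions successively to make them agree. ∎

## 5. Proof of Theorem A

Write $\omega=a\,dx+b\,dy$ and choose $\pi$ adapted to $\{ab=0\}$. Let $E_1$ be $E$ minus the strict transform of $\{b=0\}$, and let $E_2$ be $E$ minus that of $\{a=0\}$. Since $a$ and $b$ are coprime, $E=E_1\cup E_2$. Each $E_i$ contains all the corners.

Normalize as in (3), with $N$ large in terms of $\mathcal F$ and $\pi$. Write $\omega'=a'dx+b'dy$ and $X'=b'\partial_x-a'\partial_y$.

**Step 1: conjugacies that preserve a coordinate.** Along $E_1$, the function $b'\circ\Phi\circ\pi$ divides a fixed power of a local equation of $E$. By (T3) there is a t.f. function $s_1$ on $E_1$, vanishing to high order along $E$, such that
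$$\Psi_1=\varphi_{X'}^{s_1}(\Phi\circ\pi)\quad\text{satisfies}\quad x\circ\Psi_1=x\circ\pi.$$
In the same way, on $E_2$ we obtain $\Psi_2=\varphi_{X'}^{s_2}(\Phi\circ\pi)$ with $y\circ\Psi_2=y\circ\pi$.

We shall prove that $\Psi_1$ converges on $E_1$; the proof for $\Psi_2$ is the same. Let $\tilde\Psi$ be the lift of $\Psi_1$. By (2) it conjugates $\tilde{\mathcal F}$ to $\tilde{\mathcal F}'=\pi^*\mathcal F'$. It agrees with the identity to high order along $E$, and suitable local generators of the two foliations also agree to high order.

**Step 2: $\tilde\Psi$ converges everywhere on $E_1$ or nowhere.** Obtain $E^\circ$ from $E_1$ by removing the corners, the singular points, and the tangency points of dicritical components. At $p\in E^\circ$, choose submersive first integrals $\zeta,\zeta'$ of the two foliations that vanish at $p$. Then
$$\zeta'\circ\tilde\Psi=\phi(\zeta) \tag{9}$$
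for a formal diffeomorphism $\phi$. This defines a multiplicative class $\kappa_p$.

The map $\tilde\Psi$ converges at $p$ if and only if $\phi$ converges. One direction is clear. For the other, apply (A) to the system formed by (9) and $x\circ\pi\circ\tilde\Psi=x\circ\pi$. Its Jacobian is nonzero because $b'\ne0$.

On a dicritical component, restricting (9) to $E$ gives $\zeta'|_E=\phi(\zeta|_E)$, so $\phi$ converges. On an invariant component, (9) is an identity of t.f. germs, so it holds at nearby points with the same $\phi$. Thus $\kappa_p$ is invariant under holonomy transport.

Consequently, if $\tilde\Psi$ converges at one point of a component $D$, it converges on $D\cap E^\circ$. By (T2) it converges on $D\cap E_1$, including the corners, and hence at some points of each adjacent component. Since $E$ is connected, the assertion follows.

**Step 3: divergence is impossible.** Suppose $\tilde\Psi$ converges nowhere. By Step 2, $\mathcal F$ is non-dicritical and every $\kappa_p$ diverges.

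Suppose there is an attracting corner, with coordinates as in (4). Then $\tilde{\mathcal F}'$ has a generator $\tilde X'$ of the same form, with $A'(u,0)=A(u,0)$. Use (T3) to slide $\tilde\Psi$ along $\tilde X'$ so that it preserves $u$. This does not change (9), and the resulting map is
$$(u,v)\mapsto(u,\psi_u(v)),\qquad\psi_u(v)=v+\sum_{m\ge2}c_m(u)v^m,$$
with the $c_m$ holomorphic on a common disc. It intertwines the holonomy transports of the two foliations:
$$T'_u\circ\psi_{u_0}=\psi_u\circ T_u.$$

The maps $T_u$ and $T'_u$ have the same derivative $\mu_u$ at $0$, and $\mu_u\to0$ by (5). The maps $K_u=T_u/\mu_u$ and $K'_u=T'_u/\mu_u$ are normalized univalent functions on a fixed disc. By Koebe's theorem they converge, along a sequence $u\to0$, to univalent maps $K$ and $K'$. Now
$$K'_u\circ\psi_{u_0}=\Big(v+\sum_{m\ge2}c_m(u)\mu_u^{m-1}v^m\Big)\circ K_u.$$
Passing to the limit coefficient by coefficient gives $K'\circ\psi_{u_0}=K$. So $\psi_{u_0}$ converges. This is a contradiction, because $\psi_{u_0}$ represents $\kappa_{(u_0,0)}$. Since $\pi$ is adapted, there are no nodes and no tangent saddle-nodes.

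At an integrable corner of $\tilde{\mathcal F}$, the foliation $\tilde{\mathcal F}'$ has a formal first integral. It therefore has a holomorphic one $F'$, with the same exponents as $F$. Then $F'\circ\tilde\Psi=\chi(F)$ for a formal diffeomorphism $\chi$. Taking roots shows that the nearby classes $\kappa_p$ are the pull-backs by $F$ of the class of $\chi$.

Thus $(\kappa_p)$ is a divergent transverse class. By Proposition 3, $\mathcal F$ is exceptional, contrary to hypothesis.

**Step 4: gluing.** We now know that $\Psi_1$ and $\Psi_2$ converge. On $E_1\cap E_2$, the function $\sigma=s_2-s_1$ solves
$$y\big(\varphi_{X'}^\sigma(\Psi_1)\big)=y\circ\pi,$$
so it converges by (A). Since $H^1(E,\mathcal O_M|_E)=0$, we can write $\sigma=\sigma_2-\sigma_1$ with $\sigma_i$ holomorphic near $E_i$.

The functions $\sigma_i-s_i$ glue, and by (T1) they define a series $s\in\mathbb C[[x,y]]$. Subtracting the same constant from both $\sigma_i$, we may assume $s(0)=0$. Then the $\sigma_i$ vanish on $E$. Put $\Phi_0=\varphi_{X'}^{-s}(\Phi)$. By (2),
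$$\Phi_0\circ\pi=\varphi_{X'}^{-\sigma_i}(\Psi_i)\quad\text{on }E_i.$$
The right side converges, so $\Phi_0$ converges by (T1). ∎

## 6. Proof of Theorem B

Let $\Phi_*Y=Y'$ be holomorphic. Apply Theorem A to the underlying foliations. Truncating the time $s$ gives an analytic conjugacy of foliations, and we compose $\Phi$ with its inverse. After changing $X$ and $f$ by units, we may thus assume
$$\Phi=\varphi_X^s(\mathrm{id}),\qquad s\in\mathfrak m^N,\qquad Y=fX,\qquad Y'=f'X,$$
with $N$ as large as we wish. We must show that $s$ converges.

The conjugacy equation is $f'\circ\Phi=f\cdot(1+Xs)$. In particular $f'\equiv f\bmod\mathfrak m^N$. Choose $\pi$ adapted to $\{f=0\}$, and let $E_0$ be $E$ minus the strict transform of this curve. On $E_0$, define
$$\tau(z)=\int_0^{s(z)}\frac{dt}{f'(\varphi_X^t(z))}.$$
To interpret this integral, write $f'(\varphi_X^{rf'(z)}(z))=f'(z)(1+rR(r,z))$ with $R$ holomorphic. Then
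$$\tau=\int_0^{s/f'}\frac{dr}{1+rR},$$
and $s/f'$ is t.f. on $E_0$ and vanishes on $E$. So $\tau$ is t.f., vanishes on $E$, and converges exactly where $s\circ\pi$ does. Differentiation gives
$$X\tau=\frac{1+Xs}{f'\circ\Phi}-\frac1{f'}=\frac1f-\frac1{f'}.$$
Hence, for $N$ large and any local generator $\tilde X$ of $\tilde{\mathcal F}$ along $E_0$, the function $e=\tilde X\tau$ is holomorphic and vanishes on $E$.

Define $E^\circ\subset E_0$ as in Section 5. In a flow box at $p\in E^\circ$ we have $\tau=\tau_0+\phi(\zeta)$, with $\tau_0$ holomorphic and $\zeta$ a submersive first integral. This defines an additive class $\kappa_p$. On a dicritical component, restriction to $E$ shows that $\phi$ converges. On an invariant component, the class is invariant under holonomy transport. As in Step 2 above, $\tau$ converges everywhere on $E_0$ or nowhere.

Suppose it converges nowhere. Then $\mathcal F$ is non-dicritical. At an attracting corner we would have
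$$\tau(u_0,v)=\tau(u,T_u(v))+\int_u^{u_0}e(r,T_r(v))\frac{dr}{r^{k+1}}.$$
As $u\to0$, the first term on the right tends to zero coefficient by coefficient in $v$. The integral converges uniformly on a disc, by (5) and the bound $|e|\le C|v|$. So $\tau(u_0,\cdot)$ would converge, which is impossible. There are therefore no nodes and no tangent saddle-nodes.

At an integrable corner, take $\tilde X=\beta u\partial_u-\alpha v\partial_v$. It multiplies each monomial by an integer, which is zero only for powers of $F=u^\alpha v^\beta$. Since $\tilde X\tau$ converges, $\tau$ is a holomorphic function plus a formal series in $F$. Thus $(\kappa_p)$ is a divergent transverse class, and Proposition 3 gives a contradiction.

So $s\circ\pi$ converges on $E_0$. By (T2) and (T1), $s$ converges. ∎

## 7. Higher dimension

### 7.1. Unfoldings

Let $z=(x,y)$, and let $\omega_0=a_0dx+b_0dy$ have an isolated zero at the origin. An *unfolding* of $\omega_0$ is an integrable form
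$$\Omega=a\,dx+b\,dy+\sum h_i\,dq_i$$
whose restriction to $q=0$ is $\omega_0$. An *equivalence* from $\Omega$ to $\Omega'$ is a map $\xi(z,q)$ with $\xi(z,0)=z$ and $(\xi,q)^*\Omega'\wedge\Omega=0$.

We allow $\xi$ to be a formal series in $q$ with coefficients in one of the rings
$$R_0=\mathbb C[[z]],\quad R_1=R_0[1/b_0],\quad R_2=R_0[1/a_0],\quad R_{12}=R_0[1/a_0b_0].$$
Substitution is defined by Taylor's formula. Since $a_0$ and $b_0$ are coprime, $R_1\cap R_2=R_0$. Let $U$ be a small neighbourhood of $0\in\mathbb C^2$.

**Lemma 4.** *Between two formal unfoldings there is at most one equivalence over $R_{12}$ that preserves $x$. Between two holomorphic unfoldings, such an equivalence $\Xi_1$ exists. It is holomorphic near $(U\setminus\{b_0=0\})\times\{0\}$, and its Taylor coefficients in $q$ lie in $\mathcal O(U)[1/b_0]$. The analogous statements hold for an equivalence $\Xi_2$ preserving $y$, with $a_0$ in place of $b_0$.*

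*Proof.* An equivalence $(x,\eta)$ satisfies
$$\partial_{q_i}\eta=\frac{h_i}{b}\,\partial_y\eta-\frac{h_i'}{b'}(x,\eta,q),\qquad\eta|_{q=0}=y.$$
This determines its Taylor coefficients recursively, with only powers of $b_0$ as denominators.

For existence, work near a point where $b_0\neq0$. A local submersive first integral of $\omega_0$ extends to first integrals $F$ of $\Omega$ and $F'$ of $\Omega'$. Solve $F'(x,\eta,q)=F(x,y,q)$ by the implicit function theorem. These local solutions glue by uniqueness. ∎

The next lemma is a formal version of the extension theorem for integrating factors in [CeMa].

**Lemma 5.** *If (1) has a nonzero formal solution $g_0$ for $\omega_0$, it has one for every holomorphic unfolding $\Omega$ of $\omega_0$.*

*Proof.* Apply Lemma 4 to $\Omega$ and the constant unfolding $\omega_0$. For $j=1,2$ we get $\Xi_j^*\omega_0=u_j\Omega$, where $u_j\in R_j[[q]]$ equals $1$ at $q=0$. Then $g_j=(g_0\circ\Xi_j)/u_j^2$ solves (1) for $\Omega$ and restricts to $g_0$.

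The $dq_i\wedge dy$ component of (1) is
$$b\,\partial_{q_i}g-h_i\,\partial_yg=2g\,(\partial_{q_i}b-\partial_yh_i).$$
So a solution in $R_{12}[[q]]$ is determined by its restriction to $q=0$. Hence $g_1=g_2\in R_0[[q]]$. ∎

### 7.2. Approximation for unfoldings

**Proposition 6.** *Let $\Omega$ and $\Omega'$ be holomorphic unfoldings of $\omega_0$, with parameters $t$ and $c$ respectively. Let $\hat\xi(z,t)$ and $\hat c(t)$ be formal power series with*
$$\hat\xi(z,0)=z,\qquad\hat c(0)=0,\qquad(\hat\xi,\hat c)^*\Omega'\wedge\Omega=0.$$
*Then $(\hat\xi,\hat c)$ is an $\mathfrak m$-adic limit of convergent pairs with the same properties.*

*Proof.* Regard both forms as unfoldings with parameter $q=(t,c)$, and put $\hat q=(t,\hat c(t))$. Let $\Xi_1,\Xi_2$ be given by Lemma 4. Write $\varphi^s$ for the flow of $b'\partial_x-a'\partial_y$, which preserves $q$.

Where $a_0b_0\neq0$, solve
$$y(\varphi^\sigma(\Xi_1))=y,\qquad\sigma|_{q=0}=0. \tag{10}$$
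The solution $\sigma$ is holomorphic, with Taylor coefficients in $\mathcal O(U)[1/a_0b_0]$. By uniqueness, $\Xi_2=\varphi^\sigma(\Xi_1)$.

*The obstruction to gluing.* The map $(a_0,b_0)$ is finite and flat. Choose $U$ so that this map is proper onto a bidisc and the direct image of $\mathcal O_U$ is free, with basis $e_1,\dots,e_\mu$. This is also a basis of $R_0$ over $\mathbb C[[a_0,b_0]]$. For small $\varepsilon$, put
$$K_1=\{|a_0|\le\varepsilon=|b_0|\},\qquad K_2=\{|b_0|\le\varepsilon=|a_0|\}.$$
Near $(K_1\cap K_2)\times\{0\}$ there is a unique Laurent expansion
$$\sigma=\sum_{j,k,l}\sigma_{jkl}(q)\,e_j\,a_0^kb_0^l.$$
The $\sigma_{jkl}$ are holomorphic on a common neighbourhood of $0$ and vanish at $0$. On Taylor coefficients in $q$, this expansion agrees with the formal Laurent expansion in $R_{12}$.

Split $\sigma=\sigma_1-\sigma_2+\sigma^-$. Here $\sigma_1$ collects the terms with $k\ge0$, $-\sigma_2$ those with $k<0\le l$, and $\sigma^-$ those with $k,l<0$. Put $\Theta_i=\varphi^{\sigma_i}(\Xi_i)$. Both $\sigma_i$ and the equivalence $\Theta_i$ are holomorphic near $K_i\times\{0\}$ and have Taylor coefficients in $R_i$. By (2),
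$$\Theta_2=\varphi^{\sigma^-}(\Theta_1). \tag{11}$$
Let $\mathfrak a\subset\mathbb C\{q\}$ be the ideal generated by the $\sigma_{jkl}$ with $k,l<0$.

*The obstruction vanishes along $\hat q$.* The formal implicit function theorem gives $s_i\in(t)R_i[[t]]$ such that $\varphi^{s_1}(\hat\xi)$ preserves $x$ and $\varphi^{s_2}(\hat\xi)$ preserves $y$. Here the flows are taken at parameter $\hat q$. By Lemma 4, $\varphi^{s_i}(\hat\xi)=\Xi_i(z,\hat q)$. Uniqueness in (10) then gives
$$\sigma(z,\hat q)=s_2-s_1.$$
The right side has no term with both exponents negative. Therefore $\hat q^*\mathfrak a=0$.

It follows that $s:=s_1+\sigma_1(z,\hat q)=s_2+\sigma_2(z,\hat q)$ belongs to $(t)R_0[[t]]$, and that
$$\hat\xi=\varphi^{-s}\big(\Theta_1(z,\hat q)\big). \tag{12}$$
In particular $\Theta_1(z,\hat q)$ has components in $R_0[[t]]$.

*Approximation.* The ideal $\mathfrak a$ is finitely generated. By Artin's theorem there is a convergent $q(t)=(t,c(t))$ with $q^*\mathfrak a=0$ and $c\equiv\hat c\bmod(t)^N$.

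By (11), $\Theta_1(z,q(t))=\Theta_2(z,q(t))$ near $(K_1\cap K_2)\times\{0\}$. The Laurent expansion of this map has no negative power of $a_0$, because it is holomorphic near $K_1$. Likewise it has no negative power of $b_0$. So $\Theta_1(z,q(t))$ is holomorphic near the origin. It agrees with $\Theta_1(z,\hat q)$ modulo $(t)^N$.

In (12), replace $\hat q$ by $q(t)$ throughout and replace $s$ by a truncation. This gives a convergent $\xi$ such that $(\xi,c)$ has the required properties and agrees with $(\hat\xi,\hat c)$ modulo $\mathfrak m^N$. ∎

### 7.3. Proof of Theorem C

For $n=2$, truncate $s$ in Theorem A. Let $n\ge3$. By Lemma 5, the first hypothesis of Theorem C implies the second. So choose coordinates $(z,t)\in\mathbb C^2\times\mathbb C^{n-2}$ in which $\omega_0=\omega|_{t=0}$ is a non-exceptional transverse section. Choose $r$ with $(z)^r\subset(a_0,b_0)$.

Normalize as in (3), with $N=2r+1$. Write $\Phi=(\xi,\theta)$ and $\omega'=a\,dx+b\,dy+\sum h_i\,dt_i$. The vector fields
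$$V_i=a\,\partial_{t_i}-h_i\partial_x,\qquad W_i=b\,\partial_{t_i}-h_i\partial_y$$
are tangent to $\mathcal F'$ and vanish at $0$. Slide $\Phi$ successively along them, with times $s_i,s_i'$ in an ideal $J\subset\mathfrak m$. This leaves $\Phi$ unchanged modulo $J$, and changes $\theta_i$ by
$$(a\circ\Phi)s_i+(b\circ\Phi)s'_i\pmod{J^2}. \tag{13}$$
By (S), we may replace $\Phi$ by any limit of such slides.

**Step 1: make $\Phi$ the identity on the plane.** Put $\jmath=\Phi|_{t=0}$. As long as $\jmath\equiv(z,0)\bmod(z)^{r+1}$, Nakayama's lemma gives $(z)^r\subset(a\circ\jmath,b\circ\jmath)$.

Suppose $\theta(z,0)\in(z)^k$ with $k>2r$. Write
$$\theta_i(z,0)=-(a\circ\jmath)s_i-(b\circ\jmath)s_i',\qquad s_i,s_i'\in(z)^{k-r}.$$
After sliding with these times, (13) gives $\theta(z,0)\in(z)^{2k-2r}\subset(z)^{k+1}$. The congruence for $\jmath$ is preserved. The iteration converges, and in the limit $\theta(z,0)=0$.

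Now $\xi(z,0)$ is a formal conjugacy between the two plane sections. By Theorem A, a slide along a unit multiple of $b\partial_x-a\partial_y$ makes it convergent. After an analytic change of target coordinates and multiplication of $\omega'$ by a unit, we have
$$\Phi(z,0)=(z,0),\qquad\omega'|_{t=0}=\omega_0.$$
We keep the notation $a,b,h_i,V_i,W_i$ for the new $\omega'$.

**Step 2: send the parallel planes to polynomial graphs.** Let $\mathcal P$ be the finite-dimensional space of polynomial maps $\mathbb C^2\to\mathbb C^{n-2}$ of degree less than $r$. Suppose $c(t)$ is a $\mathcal P$-valued polynomial with $c(0)=0$ and
$$\theta-c(t)(\xi)\in(t)^k.$$
This holds for $k=1$ with $c=0$.

Since $(z)^r\subset(a_0,b_0)$, the part of degree $k$ in $t$ of this difference can be written as $p(t)(z)-a_0s-b_0s'$. Here $p$ takes values in $\mathcal P$, and $p$, $s=(s_i)$ and $s'=(s_i')$ are homogeneous of degree $k$ in $t$.

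Slide with times $s_i,s_i'$, and replace $c$ by $c+p$. By (13) and $c(0)=0$, the difference now lies in $(t)^{k+1}$. In the limit,
$$\Phi=\big(\hat\xi,\ \hat c(t)(\hat\xi)\big),\qquad\hat\xi(z,0)=z,\quad\hat c(0)=0.$$

**Step 3: approximate.** Let $\Omega'$ be the pull-back of $\omega'$ by the map
$$\mathbb C^2\times\mathcal P\to\mathbb C^n,\qquad(z,c)\mapsto(z,c(z)).$$
It is a holomorphic unfolding of $\omega_0$, and $(\hat\xi,\hat c)^*\Omega'=\Phi^*\omega'$. Proposition 6, with $\Omega=\omega$, gives convergent pairs $(\xi,c)$ arbitrarily close to $(\hat\xi,\hat c)$. The maps $(\xi,c(t)(\xi))$ are then analytic conjugacies arbitrarily close to $\Phi$. ∎

## 8. The square root is necessary

Consider the nilpotent foliations
$$\omega_0=x^2dy-\big(y^2-x+\tfrac12xy\big)dx,\qquad\omega_1=x^2dy-(y^2-x)dx.$$
With $x=s^2$ and $y=sw$, we have
$$\frac{\omega_0}{s^3(y^2-x)}=\frac{dw}{w^2-1}-\frac{2\,ds}{s^2}.$$
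So $g_0=x^3(y^2-x)^2$ solves (1) for $\omega_0$. A quotient of two solutions is a formal meromorphic first integral. Any such first integral is constant, because there is a saddle-node at $(s,w)=(0,1)$. Since $g_0$ is not a square, $\omega_0$ has no formal integrating factor, not even a meromorphic one.

The equation $\omega_1=0$ has formal solutions $y_\pm=\beta(x)\pm\sqrt x\,\alpha(x)$, with $\alpha(0)=1$ and $\beta(0)=0$. They diverge. Indeed, the substitution $y=-x^2u'/u$ gives $x^2(x^2u')'=xu$, and $y_\pm$ correspond to the divergent Hankel expansions of modified Bessel functions of order one.

The substitution $y=\beta+\alpha sw$ turns $\omega_1=0$ into
$$\frac{dw}{w^2-1}=2\alpha(s^2)\frac{ds}{s^2}.$$
Choose an odd formal coordinate $\tilde s$ with $d\tilde s/\tilde s^2=\alpha(s^2)\,ds/s^2$. Then
$$(x,y)\mapsto\Big(\tilde s^2,\ \frac{\tilde s}{s}\cdot\frac{y-\beta}{\alpha}\Big)$$
is a formal conjugacy from $\omega_1$ to $\omega_0$.

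The solution of (1) for $\omega_1$ is therefore unique up to a constant, and it vanishes on the divergent curve $(y-y_+)(y-y_-)=0$. An analytic conjugacy would make this solution converge, which is impossible. Thus $\omega_0$ is not rigid, although it has no formal integrating factor.
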